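\documentclass[a4paper,10pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Q}{\mathcal{Q}}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}
\newtheorem{Le}{Lemma}
\newtheorem{Pro}{Problem}
\newtheorem{Con}{Conjecture}

\begin{document}

\title{Integrability of hypoelliptic fundamental solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the fundamental solutions of every hypoelliptic operator with constant coefficients on~$\R^n$ are locally integrable if~$n\leq 4$, and that this is false for every~$n\geq 8$. The question goes back to M.~Riesz; H\"ormander answered it for~$n\leq 2$ and for~$n\geq 14$.
\end{abstract}

\section{Introduction}\label{s1}
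The Newtonian kernel and the heat kernel are smooth outside the origin and integrable near it. The operators whose fundamental solutions have the first property are well understood. Let~$P$ be a non-constant polynomial on~$\R^n$ with complex coefficients, and let~$D=-i\partial$. The operator~$P(D)$ is called hypoelliptic if a distribution~$u$ is smooth wherever~$P(D)u$ is smooth. By H\"ormander's theorem~\cite{H1}, this happens if and only if~$P(\xi)\ne0$ for large~$\xi$ and
\begin{equation}\label{Hypo}
\frac{\partial^{\alpha}P(\xi)}{P(\xi)}\to 0\quad\hbox{as }\xi\to\infty\hbox{ in }\R^n,\qquad \alpha\ne 0.
\end{equation}
The fundamental solutions of such an operator are smooth outside the origin, and any two of them differ by a smooth function. The second property is the subject of a question that M.~Riesz raised in connection with~\cite{H1} (see the introduction to~\cite{H3}).
\begin{Pro}\label{Riesz}
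Are the fundamental solutions of every hypoelliptic operator~$P(D)$ on~$\R^n$ locally integrable functions\textup?
\end{Pro}
H\"ormander returned to it in~\cite{H3} and found that the answer depends on the dimension.
\begin{Th}\label{Known}
The answer to Problem~\textup{\ref{Riesz}} is positive for~$n\leq 2$ and negative for~$n\geq 14$.
\end{Th}
As far as we know, the eleven dimensions~$3\leq n\leq 13$ have remained open. We settle eight of them.
\begin{Th}\label{Positive}
Let~$n\leq 4$ and let~$P(D)$ be hypoelliptic. Then there is~$p>1$ such that every fundamental solution of~$P(D)$ belongs to~$L^p_{\mathrm{loc}}(\R^n)$.
\end{Th}
Thus, in these dimensions,~$u$ is a function whenever~$P(D)u$ is a measure, and~$u$ is continuous whenever~$P(D)u$ is bounded.
\begin{Th}\label{Negative}
Let~$n\geq 8$. For~$(\xi,\eta,\sigma,\tau)\in\R^{n-3}\times\R\times\R\times\R$\textup, put
\begin{equation*}
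P=\big(|\xi|^2-\eta^2-5\eta\sigma^2+2\sigma^5\big)^2+\big((\sigma-\tau^3)^2-\tau^5\big)^4+\tau^{19}+i(\eta-\sigma^3)^3 .
\end{equation*}
Then~$P(D)$ is hypoelliptic\textup, but none of its fundamental solutions is an integrable function\textup, or even a measure\textup, in a neighborhood of the origin.
\end{Th}
We do not know the answer for~$n=5,6,7$.

For an elliptic operator, local integrability follows by rescaling the dyadic pieces of~$1/P$. In general, the set where~$|P|\leq t$ may be a thin neighborhood of a curved surface, and no rescaling is available. It has long been known that such curvature destroys~$L^p$ estimates for the wave operator and for other non-elliptic operators (see~\cite{L,KT}). The example in Theorem~\ref{Negative} rests on the same phenomenon; the difficulty is to combine it with~\eqref{Hypo} in few variables.

Our proof of Theorem~\ref{Positive} does not examine the shape of these sets. The argument of Zygmund's theorem on absolutely convergent Fourier series (see~\cite{Z}, Chapter~VI,~\S3) reduces the matter to the volume of one projection. To estimate this volume, we look for linear and quadratic polynomials among the combinations of derivatives of~$P$. Suitable quadratic ones always exist, since otherwise~$P$ would behave like a Hermite polynomial on some plane, which~\eqref{Hypo} forbids.

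Section~\ref{s2} contains the proof of Theorem~\ref{Positive}; the lemma on quadratic polynomials is postponed to Section~\ref{s3}. Theorem~\ref{Negative} is proved in Section~\ref{s4}. In Section~\ref{s5} we comment on both results and on the three remaining dimensions.

\section{Proof of Theorem~\ref{Positive}}\label{s2}
In this section and the next one,~$P(D)$ is hypoelliptic and~$t\geq 2$. The constants implied by~$\lesssim$ never depend on~$t$. We need the quantitative form of~\eqref{Hypo}, which follows from Theorems~$11.1.1$ and~$11.1.3$ in~\cite{H2}: for some~$\delta>0$,
\begin{equation}\label{Quant}
|\xi|^{\delta}\lesssim 1+|P(\xi)|,\qquad |\partial^{\alpha}P(\xi)|\lesssim \big(1+|P(\xi)|\big)^{1-\delta|\alpha|},\qquad \xi\in\R^n.
\end{equation}

Take a smooth function~$\chi$ supported in~$[\frac12,2]$ such that~$\sum_{j\geq1}\chi(2^{-j}s)=1$ for~$s\geq 2$. Let~$F_j$ be the inverse Fourier transform of~$G_j=\chi(2^{-j}|P|)/P$. If~$t=2^j$, then~\eqref{Quant} gives~$|\partial^{\alpha}G_j|\lesssim t^{-1-\delta|\alpha|}$, and~$|\xi|\lesssim t^{1/\delta}$ on the support of~$G_j$. Integration by parts yields
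\begin{equation}\label{Decay}
|F_j(x)|\lesssim t^{n/\delta}\big(1+t^{\delta}|x|\big)^{-K}
\end{equation}
for every fixed~$K$. The tempered distribution~$F=\sum_{j\geq 1}F_j$ is therefore integrable outside any neighborhood of the origin. Its Fourier transform is smooth and equals~$1/P$ where~$|P|\geq 2$. Hence~$P(D)F$ differs from the Dirac mass by a smooth function, and~$F$ differs from every fundamental solution by a smooth function.

Put~$\Omega_t=\{\xi\mid |P(\xi)|\leq t\}$. By a~$k$-dimensional \emph{shadow} we mean the image of~$\Omega_t$ under a linear surjection~$\R^n\to\R^k$ that does not depend on~$t$.
\begin{Le}\label{Criterion}
Let~$n\geq 2$. If some~$(n-1)$-dimensional shadow has measure~$\lesssim t^2\log t$\textup, then~$F\in L^p(\R^n)$ for some~$p>1$.
\end{Le}
\begin{proof}
We may assume that the surjection forgets the last coordinate. Let~$t=2^j$. On any line, the real and imaginary parts of~$P$ have boundedly many intervals of monotonicity. Hence the variation of~$G_j$ along any line is~$\lesssim t^{-1}$. Since also~$|G_j|\lesssim t^{-1}$, we get
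\begin{equation*}
\int_{\R^n}|G_j(\xi+he_n)-G_j(\xi)|^2\,d\xi\lesssim ht^{-2}\cdot t^2\log t,\qquad h>0.
\end{equation*}
By the Plancherel theorem, the integral of~$|F_j|^2$ over the layer~$S_h=\{1\leq h|x_n|\leq 2\}$ is~$\lesssim h\log t$. Let~$B$ be the ball~$|x|\leq t^{-\delta/2}$. Then~$|S_h\cap B|\lesssim h^{-1}t^{-\delta/2}$, so
\begin{equation*}
\int_{S_h\cap B}|F_j|\lesssim t^{-\delta/4}(\log t)^{1/2}.
\end{equation*}
The part of~$B$ where~$|x_n|\geq t^{-1-n/\delta}$ is covered by~$O(\log t)$ layers. By~\eqref{Decay}, the integral of~$|F_j|$ over the rest of~$\R^n$ is~$\lesssim t^{-1}$. Thus~$\|F_j\|_{L^1}\lesssim t^{-\delta/5}$, while~$\|F_j\|_{L^{\infty}}\lesssim t^{n/\delta}$. Consequently,~$\sum_j\|F_j\|_{L^p}<\infty$ if~$p$ is close to~$1$.
\end{proof}

The next lemma records two standard consequences of~\eqref{Hypo}.
\begin{Le}\label{Weights}
Assign to the coordinates~$\xi_i$ non-negative integer weights~$a_i$\textup, not all zero. Let~$q$ be the sum of the terms of~$P$ of the highest weight.
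\begin{enumerate}
\item[\textup{(a)}] The polynomial~$q$ does not depend on the coordinates of weight~$0$.
\item[\textup{(b)}] Let~$\xi\in\R^n$ have a non-zero coordinate of positive weight\textup, and let~$q(\xi)=0$. Then~$\partial_iq(\xi)=0$ whenever~$a_i=1$.
\end{enumerate}
\end{Le}
\begin{proof}
Let~$m$ be the weight of~$q$. At the point~$(\lambda^{a_1}\xi_1,\ldots,\lambda^{a_n}\xi_n)$, as~$\lambda\to+\infty$, we have
\begin{equation*}
P=\lambda^m q(\xi)+O(\lambda^{m-1}),\qquad \partial_iP=\lambda^{m-a_i}\big(\partial_iq(\xi)+o(1)\big).
\end{equation*}
Together with~\eqref{Hypo}, this gives~(b). If~$a_i=0$, it gives~$\partial_iq(\xi)=0$ for almost every~$\xi$, which is~(a).
\end{proof}

Let~$\D$ be the real linear span of the real and imaginary parts of all derivatives~$\partial^{\alpha}P$, including~$P$ itself. This finite-dimensional space contains the constants and is invariant under differentiation, hence under translations. It does not depend on the choice of linear coordinates. By~\eqref{Quant},
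\begin{equation}\label{Small}
|g|\lesssim t\quad\hbox{on }\Omega_t\quad\hbox{for every }g\in\D.
\end{equation}

We will often split the coordinates as~$\xi=(\sigma,y)$, where the group~$\sigma$ may be empty. Then~$\deg$ denotes the degree in~$y$. We write~$m=\deg P$ and let~$H$ be the part of~$P$ that is homogeneous of degree~$m$ in~$y$. Since~$|P|\to\infty$ at infinity,~$m\geq1$. By Lemma~\ref{Weights}(a), the form~$H$ does not depend on~$\sigma$. If there are at least three coordinates in~$y$, then~$m\geq 2$: otherwise~$H$ would have a non-trivial real kernel, and~$P$ would be constant on it.

\begin{Le}\label{Completion}
Let~$0\leq k<n$. If some~$k$-dimensional shadow has measure at most~$M(t)$\textup, then some~$(k+1)$-dimensional shadow has measure~$\lesssim tM(t)$. For~$k=0$ we take~$M(t)=1$.
\end{Le}
\begin{proof}
Let the given surjection be~$(\sigma,y)\mapsto\sigma$. Differentiating~$P$ suitably~$m-1$ times in~$y$ and taking the real or the imaginary part, we find an element~$\ell(y)+c(\sigma)$ of~$\D$, where~$\ell$ is a non-zero linear form. By~\eqref{Small} and the Fubini theorem, the map~$(\sigma,y)\mapsto(\sigma,\ell(y))$ has the required property.
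\end{proof}

Lemmas~\ref{Criterion} and~\ref{Completion} already cover the case~$n=3$. For~$n=4$ we have to save one more factor of~$t$, and the next lemma is the source of this saving.
\begin{Le}\label{Quadrics}
Let~$\xi=(\sigma,y)$ and~$m\geq 2$. Let~$N$ be the space of vectors~$u$ in the~$y$-space such that~$\partial_uh=0$ for all~$h\in\D$ with~$\deg h\leq 1$.
\begin{enumerate}
\item[\textup{(a)}] There is~$g\in\D$ such that~$\deg g=2$ and~$\partial_ug=0$ for all~$u\in N$.
\item[\textup{(b)}] Let~$\Q$ be the space of quadratic forms spanned by the real and imaginary parts of~$\partial_y^{\alpha}H$\textup,~$|\alpha|=m-2$. Then either~$\dim\Q\geq2$\textup, or~$\Q$ is spanned by a non-zero semidefinite form.
\end{enumerate}
\end{Le}
Its proof is given in Section~\ref{s3}. We need two more tools for estimating sections of~$\Omega_t$.
\begin{Le}\label{Wronskian}
Let~$\xi=(\sigma,x,w)$\textup, where~$\sigma\in\R$ and the group~$x$ may be empty. Suppose that~$\D$ contains~$b(\sigma)\cdot w+f(\sigma,x)$\textup, where~$b$ is a non-zero vector polynomial and~$b(0)=0$. Then there is a non-zero linear form~$\ell(w)$ whose oscillation on every section of~$\Omega_t$ with fixed~$(\sigma,x)$ is~$\lesssim t/(1+|\sigma|)$.
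\end{Le}
\begin{proof}
The span of the components of~$b$ has a basis of monic polynomials~$b_1,\ldots,b_r$ of degrees~$d_1>\dots>d_r$. Since~$b(0)=0$, we have~$d_r\geq 1$, and so~$d_1\geq r$. Write~$b(\sigma)\cdot w=\sum_i b_i(\sigma)\ell_i(w)$; the linear forms~$\ell_i$ are non-zero. Take two points of one section, and let~$z_i$ be the difference of the values of~$\ell_i$ at them. Applying~\eqref{Small} to the derivatives of the given polynomial in~$\sigma$, we get
\begin{equation*}
\Big|\sum_{i=1}^r b_i^{(j)}(\sigma)z_i\Big|\lesssim t,\qquad j=0,1,\ldots
\end{equation*}
The choice~$j=d_1$ gives~$|z_1|\lesssim t$. As~$|\sigma|\to\infty$, the matrix~$\big(\sigma^{j-d_i}b_i^{(j)}(\sigma)\big)$, where~$0\leq j<r$, tends to the matrix~$\big(d_i(d_i-1)\cdots(d_i-j+1)\big)$. The determinant of the latter is a non-zero Vandermonde determinant. Hence~$|\sigma^{d_1}z_1|\lesssim|\sigma|^{r-1}t$ for large~$|\sigma|$, and we may take~$\ell=\ell_1$.
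\end{proof}

The second tool is elementary. Let~$Q$ be a fixed non-degenerate real quadratic form on~$\R^2$. For every real affine function~$l$, every square~$S$ of side~$\lesssim t$, and every~$T\geq t$,
\begin{equation}\label{Area}
\big|\{x\in S\mid |Q(x)+l(x)|\leq T\}\big|\lesssim T\log t.
\end{equation}
Indeed, after an affine change of variables,~$Q+l$ becomes~$\pm|x|^2+c$ or~$x_1x_2+c$. In the first case the area is~$\lesssim T$. In the second case we integrate~$\min(t,T/|x_1|)$ over an interval of length~$\lesssim t$.

\paragraph{Proof of Theorem~\ref{Positive}.}
For~$n=1$ the fundamental solutions are locally bounded. For~$n=2,3$, Lemma~\ref{Completion} gives an~$(n-1)$-dimensional shadow of measure~$\lesssim t^{n-1}$, and Lemma~\ref{Criterion} applies. Let~$n=4$. By the same lemmas, it suffices to find a two-dimensional shadow of measure~$\lesssim t\log t$ or a three-dimensional one of measure~$\lesssim t^2\log t$.

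\emph{Step 1.} We apply Lemma~\ref{Quadrics} with the group~$\sigma$ empty. Then~$N$ is the common kernel of the linear forms in~$\D$, so the linear part of~$g$ lies in~$\D$. Hence~$\D$ contains a non-zero quadratic form~$Q$. In suitable coordinates,~$Q=\pm\xi_1^2\pm\dots\pm\xi_r^2$, and~$|\xi_1|,\ldots,|\xi_r|\lesssim t$ on~$\Omega_t$ by~\eqref{Small}.

Suppose that~$r=4$. Then~$\D$ contains all linear forms, and therefore~$\Q\subset\D$. If~$\Q$ contains a non-zero degenerate form, we take that form as~$Q$. If~$\Q$ contains a definite form, then~$|\xi|\lesssim t^{1/2}$ on~$\Omega_t$, and we are done. Otherwise, by Lemma~\ref{Quadrics}(b), there are~$Q_1,Q_2\in\Q$ all of whose non-trivial linear combinations are non-degenerate. The map~$(Q_1,Q_2)$ is then a submersion outside the origin. By homogeneity, the part of~$\Omega_t$ where~$R\leq|\xi|\leq 2R$ has volume~$\lesssim R^4(t/R^2)^2=t^2$. Thus~$|\Omega_t|\lesssim t^2\log t$. By~\eqref{Small} and the Taylor formula, the unit neighborhood of~$\Omega_t$ lies in~$\Omega_{Ct}$. So every three-dimensional shadow has measure~$\lesssim t^2\log t$ as well.

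If~$r=2$ or~$r=3$, then~\eqref{Area} shows that the shadow in the coordinates~$\xi_1,\ldots,\xi_r$ has measure~$\lesssim t^{r-1}\log t$, which is enough. We are left with the case~$r=1$.

\emph{Step 2.} Now~$\xi=(\sigma,y)\in\R\times\R^3$, and~$|\sigma|\lesssim t^{1/2}$ on~$\Omega_t$. We apply Lemma~\ref{Quadrics} to this splitting. After differentiating~$g$ several times in~$\sigma$, we may assume that
\begin{equation}\label{Normal}
g=Q(y)+b(\sigma)\cdot y+c(\sigma),
\end{equation}
where~$Q$ is a non-zero quadratic form with constant coefficients. We still have~$\partial_ug=0$ for~$u\in N$.

We may assume that~$Q$ is degenerate or definite. Indeed, if~$Q$ has rank~$3$, then~$N=\{0\}$. Every form in~$\Q$ is the quadratic part of an element of~$\D$ of the type~\eqref{Normal}, so we may replace~$Q$ with any non-zero form in~$\Q$. It remains to use Lemma~\ref{Quadrics}(b) and the fact that a two-dimensional space of real forms in three variables contains a non-zero degenerate form.

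We may also assume that~$b(0)=0$. Indeed, consider the linear forms~$y\mapsto\nabla_yh(0)\cdot y$, where~$h\in\D$ and~$\deg h\leq1$. By the translation invariance of~$\D$, their common kernel is~$N$. Hence~$y\mapsto b(0)\cdot y$ is one of them, and we subtract the corresponding~$h$ from~$g$.

There are three cases.
\begin{enumerate}
\item \emph{The form~$Q$ has rank~$1$.} In suitable coordinates~$y=(x,w)\in\R\times\R^2$,
\begin{equation*}
g=\pm x^2+b_0(\sigma)x+b_1(\sigma)\cdot w+c(\sigma).
\end{equation*}
If~$b_1\equiv0$, then for each~$\sigma$ the coordinate~$x$ is confined to a set of length~$\lesssim t^{1/2}$. The shadow in the coordinates~$(\sigma,x)$ then has measure~$\lesssim t$. Let~$b_1\not\equiv 0$. Since~$|\partial_xg|\lesssim t$, for each~$\sigma$ the coordinate~$x$ lies in an interval of length~$\lesssim t$. By Lemma~\ref{Wronskian}, the shadow in the coordinates~$(\sigma,x,\ell(w))$ has measure
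\begin{equation*}
\lesssim\int_{|\sigma|\lesssim t^{1/2}}\frac{t^2\,d\sigma}{1+|\sigma|}\lesssim t^2\log t.
\end{equation*}

\item \emph{The form~$Q$ has rank~$2$.} In suitable coordinates~$y=(x,w)\in\R^2\times\R$,
\begin{equation*}
g=Q(x)+b_0(\sigma)\cdot x+b_1(\sigma)w+c(\sigma).
\end{equation*}
Since~$|\nabla_xg|\lesssim t$, for each~$\sigma$ the point~$x$ lies in a square of side~$\lesssim t$. The polynomial~$b_1$ is either zero or non-constant. Put~$\tilde g=g$ in the first case, and~$\tilde g=g-(b_1/b_1')\partial_{\sigma}g$ in the second. For~$|\sigma|$ larger than some constant,~$\tilde g$ does not depend on~$w$, equals~$Q(x)$ plus an affine function of~$x$, and satisfies~$|\tilde g|\lesssim|\sigma|t$ on~$\Omega_t$. By~\eqref{Area}, the shadow in the coordinates~$(\sigma,x)$ has measure
\begin{equation*}
\lesssim t^2+\int_{|\sigma|\lesssim t^{1/2}}|\sigma|\,t\log t\,d\sigma\lesssim t^2\log t.
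\end{equation*}

\item \emph{The form~$Q$ is definite.} Passing to the coordinates~$(\sigma,y+\sigma e)$ with a suitable~$e\in\R^3$, we may assume that~$b(0)=b'(0)=0$. If~$b\not\equiv0$, we apply Lemma~\ref{Wronskian} to~$\partial_{\sigma}g$. It shows that the shadow in the coordinates~$(\sigma,\ell(y))$ has measure~$\lesssim t\log t$. If~$b\equiv 0$, then~$c'\in\D$, and on~$\Omega_t$ we have
\begin{equation*}
|y|^2\lesssim t+|c(\sigma)|\lesssim t+|\sigma c'(\sigma)|\lesssim t^{3/2}.
\end{equation*}
The shadow in the coordinates~$(\sigma,y_1,y_2)$ has measure~$\lesssim t^{1/2}t^{3/2}=t^2$.\qed
\end{enumerate}

\section{Proof of Lemma~\ref{Quadrics}}\label{s3}
Let~$\D_k=\{g\in\D\mid\deg g\leq k\}$; a polynomial of negative degree is zero. We use one observation twice. If a real differential operator~$L$ with constant coefficients annihilates~$\D_k$, then
\begin{equation}\label{Lowering}
\deg Lg\leq\deg g-k-1,\qquad g\in\D.
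\end{equation}
This is clear if~$\deg g\leq k$. Otherwise,~$\partial_y^{\alpha}Lg=L\partial_y^{\alpha}g=0$ for all~$\alpha$ with~$|\alpha|=\deg g-k$.

Choose coordinates~$y=(y',y'')$ such that~$N=\{y'=0\}$. We give weight~$0$ to~$\sigma$, weight~$1$ to~$y'$, and weight~$2$ to~$y''$. By~\eqref{Lowering} with~$k=1$, each differentiation in~$y''$ lowers the degree of an element of~$\D$ by at least~$2$. Hence~$P$ has no terms of weight greater than~$m$. In particular,~$H$ depends only on~$y'$, and the highest weight is exactly~$m$. By Lemma~\ref{Weights}(a), the part~$q$ of~$P$ of weight~$m$ does not depend on~$\sigma$. Therefore, every derivative of~$P$ in~$y$ of total weight~$m$ is a constant, equal to the same derivative of~$q$.

\paragraph{Proof of (a).}
Suppose that no such~$g$ exists. Fix a vector~$a$ in the~$y'$-space with~$H(a)\ne0$. If~$g\in\D_2$ and~$u\in N$, then~$\partial_ug$ is a polynomial in~$\sigma$ alone. So, by our assumption, the functional~$g\mapsto\partial_a^2g(0)$ on~$\D_2$ vanishes on the common kernel of the functionals~$g\mapsto\partial_{\sigma}^{\beta}\partial_ug(0)$,~$u\in N$. Hence it is a finite linear combination of them. In other words, there are~$u,u_{\beta}\in N$ such that the operator
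\begin{equation*}
L=\partial_a^2-\partial_u-\sum_{\beta\ne0}\partial_{\sigma}^{\beta}\partial_{u_{\beta}}
\end{equation*}
satisfies~$Lg(0)=0$ for all~$g\in\D_2$. Since~$\D_2$ is translation invariant,~$L$ annihilates it. By~\eqref{Lowering},~$\deg LP\leq m-3$.

Let~$i+2j=m-2$. Then~$\partial_a^i\partial_u^jLP=0$. The terms with~$\beta\ne0$ contribute nothing here, because~$\partial_a^i\partial_u^j\partial_{u_{\beta}}P$ is a constant. Thus
\begin{equation*}
\partial_a^{i+2}\partial_u^{j}q=\partial_a^{i}\partial_u^{j+1}q.
\end{equation*}
It follows that~$\partial_a^i\partial_u^jq=m!\,H(a)\ne0$ whenever~$i+2j=m$. In particular,~$u\ne0$, and
\begin{equation*}
q\Big(sa-\frac u2\Big)=H(a)\sum_{i+2j=m}\frac{m!}{i!\,j!}\Big(-\frac12\Big)^js^i,\qquad s\in\R.
\end{equation*}
The sum is the Hermite polynomial of degree~$m$, whose zeros are real and simple. So there is a non-zero real point at which~$q=0$ and~$\partial_aq\ne0$. This contradicts Lemma~\ref{Weights}(b).

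\paragraph{Proof of (b).}
Clearly,~$\Q\ne\{0\}$. Suppose that~$\Q$ is spanned by one form~$Q$. If~$m\geq3$, there is a non-zero real cubic form all of whose first derivatives are multiples of~$Q$. Its derivatives along some hyperplane vanish, so it is the cube of a linear form. Hence~$Q$ has rank~$1$. If~$m=2$, then~$H$ is a multiple of~$Q$. An indefinite form has a real zero at which its gradient does not vanish. This is excluded by Lemma~\ref{Weights}(b), applied with weight~$0$ for~$\sigma$ and weight~$1$ for~$y$.\qed

\section{Proof of Theorem~\ref{Negative}}\label{s4}
We write~$P=W^2+V^4+\tau^{19}+iU^3$, where
\begin{equation*}
U=\eta-\sigma^3,\qquad V=(\sigma-\tau^3)^2-\tau^5,\qquad W=|\xi|^2-\eta^2-5\eta\sigma^2+2\sigma^5.
\end{equation*}
\begin{Le}\label{IsHypo}
The operator~$P(D)$ is hypoelliptic.
\end{Le}
\begin{proof}
Define~$\Lambda\geq 1$ by~$\Lambda^{19}=1+W^2+V^4+|\tau|^{19}+|U|^3$. We obtain successively
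\begin{equation*}
|\tau|\leq\Lambda,\qquad|\sigma-\tau^3|\lesssim\Lambda^{5/2},\qquad|\sigma|\lesssim\Lambda^3,\qquad|\eta|\lesssim\Lambda^9,\qquad|\xi|\lesssim\Lambda^9.
\end{equation*}
In particular,~$\Lambda\to\infty$ at infinity. If~$\tau\leq-2$, then~$V^4\geq\tau^{20}\geq2|\tau|^{19}$. Hence, whatever the sign of~$\tau$, we have~$|P|\gtrsim\Lambda^{19}$ outside a compact set. Since~$\partial_{\sigma}W=-10\sigma U$, the bounds above give
\begin{equation*}
|\nabla W|\lesssim\Lambda^{28/3},\qquad|\nabla V|\lesssim\Lambda^{9/2},\qquad|\nabla U|\lesssim\Lambda^{6}.
\end{equation*}
Therefore,
\begin{equation*}
|\nabla P|\lesssim\Lambda^{19/2+28/3}+\Lambda^{57/4+9/2}+\Lambda^{18}+\Lambda^{38/3+6}\lesssim\Lambda^{19-1/6}.
\end{equation*}
So~$\nabla P/P\to0$ at infinity. This implies that~$P(\zeta+h)/P(\zeta)\to1$ as~$\zeta\to\infty$, uniformly for~$|h|\leq1$. These are polynomials in~$h$ of bounded degree, so their coefficients converge. This is~\eqref{Hypo}.
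\end{proof}

Next we construct measures that detect the size of~$1/P$ and have small Fourier transforms.
\begin{Le}\label{Test}
There are compactly supported signed measures~$\mu_{\lambda}$ on~$\R^n$\textup, defined for large~$\lambda$\textup, with the following properties as~$\lambda\to\infty$.
\begin{enumerate}
\item[\textup{(a)}] We have~$|P|\geq2$ on the support of~$\mu_{\lambda}$\textup, and~$\int P^{-1}\,d\mu_{\lambda}$ tends to a non-zero limit.
\item[\textup{(b)}] The Fourier transforms~$\hat\mu_{\lambda}$ are uniformly bounded and tend to zero at every point.
\end{enumerate}
\end{Le}
\begin{proof}
Fix~$\varphi\in C_0^{\infty}(\R)$ with integral~$1$. The function
\begin{equation*}
K(q)=\int_0^1\frac{ds}{1+4q^2+16s^4}
\end{equation*}
is smooth and is not a polynomial. So there is a real function~$\psi$, the tenth derivative of a function in~$C_0^{\infty}(\R)$, such that~$\int K\psi\ne0$.

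Let~$S^4$ be the unit sphere of the subspace~$\R^5\subset\R^{n-3}$, with normalized surface measure~$d\omega$. Put~$\sigma_0=\lambda^3+\lambda^{5/2}$. To~$\omega\in S^4$,~$s\in[0,1]$, and~$p,q\in\R$ we assign the point
\begin{equation*}
\tau=\lambda,\qquad\sigma=\sigma_0+\lambda^{9/4}s,\qquad\eta=\sigma^3+\lambda^4p,\qquad\xi=r\omega,
\end{equation*}
where
\begin{equation*}
r=\eta+\frac32\sigma^2-\frac98\sigma+\frac{\lambda^4p}{\sigma_0}+\lambda^{1/2}q.
\end{equation*}
Let~$\mu_{\lambda}$ be the image of the measure~$\lambda^{-8}r^3\varphi(p)\psi(q)\,d\omega\,ds\,dp\,dq$ under this map.

On the support of this measure,~$r=\lambda^9(1+o(1))$,~$U=\lambda^4p$, and~$V=\lambda^{19/4}(2s+o(1))$. Moreover,
\begin{align*}
r^2&=\sigma^6+3\sigma^5+2\sigma^3U+3\sigma^2U+2\sigma^3\Big(\frac{U}{\sigma_0}+\lambda^{1/2}q\Big)+O(\lambda^9),\\
\eta^2+5\eta\sigma^2-2\sigma^5&=\sigma^6+3\sigma^5+2\sigma^3U+5\sigma^2U+O(\lambda^8).
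\end{align*}
Since~$\sigma^2U(\sigma/\sigma_0-1)=O(\lambda^{37/4})$, subtraction gives~$W=\lambda^{19/2}(2q+o(1))$. Thus
\begin{equation*}
P=\lambda^{19}\big(1+4q^2+16s^4+o(1)\big)
\end{equation*}
uniformly, and~$\int P^{-1}\,d\mu_{\lambda}\to\int K\psi$. This proves~(a).

Let~$x\in\R^5$,~$y_1$, and~$y_2$ be the variables dual to the first five coordinates of~$\xi$, to~$\eta$, and to~$\sigma$. The other variables do not affect~$|\hat\mu_{\lambda}|$. Put~$X=\lambda^{1/2}|x|$. To prove~(b), it suffices to show that
\begin{equation}\label{Fourier}
|\hat\mu_{\lambda}|\lesssim X^2(1+X)^{-9}
\end{equation}
uniformly in~$\lambda$. By continuity, we may assume that~$x\ne0$. We have
\begin{equation*}
\int_{S^4}e^{ir\omega\cdot x}\,d\omega=3\,\frac{\sin r|x|-r|x|\cos r|x|}{r^3|x|^3}.
\end{equation*}
Consequently,
\begin{equation}\label{Split}
|\hat\mu_{\lambda}|\lesssim\lambda^{-8}\sum_{\theta=\pm|x|}\Big(|x|^{-3}|J_0(\theta)|+|x|^{-2}|J_1(\theta)|\Big),
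\end{equation}
where
\begin{equation*}
J_k(\theta)=\iiint r^ke^{i(\theta r+y_1\eta+y_2\sigma)}\varphi(p)\psi(q)\,ds\,dp\,dq.
\end{equation*}
The variables in the phase separate. Namely, it equals~$\Phi(s)+Zp+\lambda^{1/2}\theta q$, where
\begin{equation*}
Z=\lambda^4\Big(\theta+y_1+\frac{\theta}{\sigma_0}\Big),\qquad\Phi(s)=(\theta+y_1)\sigma^3+\frac32\theta\sigma^2+\Big(y_2-\frac98\theta\Big)\sigma.
\end{equation*}
For~$k=0,1$, the factor~$r^k$ is a sum of at most three terms of the form~$a(s)$,~$a(s)p$, or~$a(s)q$, with~$\sup|a|+\Var a\lesssim\lambda^{9k}$. So~$J_k$ is a sum of at most three products of one-dimensional integrals.

By the choice of~$\psi$, the integral in~$q$ is~$\lesssim X^9(1+X)^{-20}$. The integral in~$p$ is~$\lesssim(1+|Z|)^{-4}$, and the integral in~$s$ is~$\lesssim\lambda^{9k}$. If~$|Z|\geq\lambda^{1/2}X/10$, the product of the last two is~$\lesssim\lambda^{9k-2}X^{-4}$. If~$|Z|<\lambda^{1/2}X/10$, then~$|6\sigma\lambda^{-4}Z|\leq|\theta|$ for large~$\lambda$. Since~$\sigma\geq\sigma_0$, we get
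\begin{equation*}
|\Phi''(s)|=\lambda^{9/2}\Big|6\sigma\lambda^{-4}Z+3\theta-6\theta\frac{\sigma}{\sigma_0}\Big|\geq2\lambda^{9/2}|\theta|=2\lambda^4X.
\end{equation*}
The van der Corput lemma (see~\cite{S}, Chapter~VIII,~\S1.2) bounds~$\big|\int_0^1ae^{i\Phi}\big|$ by an absolute constant times~$(\sup|a|+\Var a)(\min|\Phi''|)^{-1/2}$. So the integral in~$s$ is now~$\lesssim\lambda^{9k-2}X^{-1/2}$. In both cases,
\begin{equation*}
|J_k(\theta)|\lesssim\lambda^{9k-2}X^5(1+X)^{-10}.
\end{equation*}
Substituting this and~$|x|=\lambda^{-1/2}X$ into~\eqref{Split}, we obtain~\eqref{Fourier}.
\end{proof}

\paragraph{Proof of Theorem~\ref{Negative}.}
By Lemma~\ref{IsHypo}, we may use the distribution~$F$ constructed at the beginning of Section~\ref{s2}. Suppose that some fundamental solution is a measure near the origin. Then so is~$F$. Since~$F$ is integrable outside any neighborhood of the origin, it is a finite measure on~$\R^n$. We have~$\hat F=1/P$ on the support of~$\mu_{\lambda}$, so the Fubini theorem gives
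\begin{equation*}
\int P^{-1}\,d\mu_{\lambda}=\int\hat\mu_{\lambda}\,dF.
\end{equation*}
The right-hand side tends to zero by Lemma~\ref{Test}(b) and dominated convergence. This contradicts Lemma~\ref{Test}(a).\qed

\section{Examples and conjectures}\label{s5}
One cannot take~$p=2$ in Theorem~\ref{Positive}: the heat kernel on~$\R^{3+1}$ is locally in~$L^p$ only for~$p<\frac53$. Two classical operators that are not hypoelliptic explain the role of Lemma~\ref{Quadrics}. The forward fundamental solution of the Schr\"odinger operator on~$\R^{2+1}$ has modulus inversely proportional to time, so it is not locally integrable. The symbol of this operator violates part~(a) of the lemma. The forward fundamental solution of the wave operator on~$\R^{3+1}$ is a singular measure, and the symbol violates part~(b).

The number~$8$ in Theorem~\ref{Negative} comes from the following informal count. On the set where~$|P|\approx\lambda^{19}$, the variable~$\xi$ runs over a spherical layer of radius~$\lambda^9$ and thickness~$\lambda^{1/2}$. To cut this layer into flat boxes, one needs~$\lambda^{17/4}$ pieces in each of the~$n-4$ angular directions. The interval of~$\sigma$ used in Lemma~\ref{Test} needs~$\lambda^2$ pieces. Each box contributes about~$\lambda^{-19}$ to the~$L^1$ norm, and~$4\cdot\frac{17}{4}+2=19$. The three variables~$\eta,\sigma,\tau$ serve to make the layer almost as thin as~\eqref{Hypo} allows. We have not found a construction of this kind in seven variables, and this is our only evidence for the following statement.
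\begin{Con}\label{Seven}
The answer to Problem~\textup{\ref{Riesz}} is positive for~$n\leq7$.
\end{Con}
Lemma~\ref{Criterion} holds in every dimension, and a finer study of the space~$\D$ might verify its hypothesis for~$n=5$. For~$n\geq6$ this hypothesis fails even for the Laplacian. There one has to use the actual thickness of~$\Omega_t$ in each direction, and not only the existence of some~$\delta>0$ in~\eqref{Quant}.

\begin{thebibliography}{9}
\bibitem{H1} L.~H\"ormander, \emph{On the theory of general partial differential operators}, Acta Math. {\bf 94} (1955), 161--248.
\bibitem{H2} L.~H\"ormander, \emph{The analysis of linear partial differential operators II}, Springer, 1983.
\bibitem{H3} L.~H\"ormander, \emph{On local integrability of fundamental solutions}, Ark. Mat. {\bf 37} (1999), 121--140.
\bibitem{KT} C.~E.~Kenig, P.~A.~Tomas, \emph{$L^p$ behavior of certain second order partial differential operators}, Trans. Amer. Math. Soc. {\bf 262} (1980), 521--531.
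\bibitem{L} W.~Littman, \emph{The wave operator and~$L_p$ norms}, J. Math. Mech. {\bf 12} (1963), 55--68.
\bibitem{S} E.~M.~Stein, \emph{Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}, Princeton University Press, 1993.
\bibitem{Z} A.~Zygmund, \emph{Trigonometric series}, Vol.~I, 2nd ed., Cambridge University Press, 1959.
\end{thebibliography}

\end{document}
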